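\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\eps{\varepsilon}
\def\tr{\operatorname{tr}}
\def\TV{\mathrm{TV}}
\def\Fb{\overline{\F}_p}

\begin{document}
\title{Cutoff for power maps with small noise modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60J10, 11L07, 11T23}

\begin{abstract}
Fix $d\geq 2$ and consider the Markov chain $X_{n+1}=aX_n^d+\eps_{n+1}$ modulo a prime $p$, with noise uniform on an interval of length $K$. Suppose that $\log K/\sqrt{\log p}\to\infty$. We prove that for every large prime and almost every starting point the chain equidistributes abruptly at the entropic time $\log p/\log K$. For the cube-and-add and square-and-add chains with bounded noise, we lower He's bound $p^{1+o(1)}$ for the mixing time to $\exp(O(\sqrt{\log p}))$. Both results follow from an estimate for bilinear forms in binomial exponential sums, which also shows that power maps equidistribute unions of intervals of length $p^{o(1)}$.
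\end{abstract}
\maketitle

\section{Introduction}
Let $p$ be a prime. A map $f:\F_p\to\F_p$ and a sequence $\eps_1,\eps_2,\ldots$ of independent, identically distributed residues define a Markov chain
\begin{equation}\label{eq:chain}
X_{n+1}=f(X_n)+\eps_{n+1}.
\end{equation}
We write $\mu_x^n$ for the law of $X_n$ given $X_0=x$, and $U$ for the uniform distribution. If $f$ is the identity and the noise is uniform on $\{-1,0,1\}$, then about $p^2$ steps are needed to bring $\mu_x^n$ close to $U$ in total variation. Chung--Diaconis--Graham \cite{CDG} discovered that for $f(x)=2x$ it takes only $O(\log p\log\log p)$ steps. For linear maps the transition is often known to be abrupt, a phenomenon called \emph{cutoff}; see Eberhard--Varj\'u \cite{EV} and the conditional results of Breuillard--Varj\'u \cite{BV}. When $f$ is a random bijection, Chatterjee--Diaconis \cite{CD} proved that $O(\log p)$ steps suffice, and Ben-Hamou--Peres \cite{BP} proved cutoff at the time when the accumulated entropy of the noise reaches $\log p$.

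Much less is known for explicit non-linear maps. Chatterjee and Diaconis asked for concrete examples of the speedup, and Diaconis--He--Isaacs \cite{DHI} raised the problem of the \emph{square-and-add chain} $X_{n+1}=X_n^2\pm1$. He \cite{He} obtained the bound $p^{1+o(1)}$ for bijections given by non-linear rational functions of bounded degree, such as $x^3$ when $p\equiv2\bmod 3$. He obtained the same bound for the lazy square-and-add chain when $p\equiv 3\bmod 4$, and left the true order open. For $p\equiv1\bmod4$ even the uniqueness of the stationary distribution is stated there as a conjecture. For $f(x)=1/x$, He--Pham--Xu \cite{HPX} proved that the mixing time has order $\log p$ (see also \cite{ShkCDG}). Their proof uses expansion in $\mathrm{SL}_2(\F_p)$, which is not available for maps of higher degree.

In this paper we treat the power maps
\[ f(x)=ax^d,\qquad a\in\F_p^\times,\quad d\geq2, \]
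for every large prime $p$. The main technical result is Proposition \ref{prop:main}, which says that a slowly varying function of $x$ cannot correlate with a slowly varying function of $ax^d$.

Throughout, $d$ is fixed. The letters $c,C$ denote positive constants which, like all implied constants, depend only on $d$ and may change from one statement to the next. Our savings are measured by
\[ \eta(K):=\exp\left(-\frac{(\log K)^2}{\log p}\right),\qquad 1\leq K\leq p. \]

\subsection{Cutoff for power maps}
If the noise takes $K$ values, then $\mu_x^n$ is supported on at most $K^n$ points, so at least $\log p/\log K$ steps are necessary. Our first result says that this number of steps is also asymptotically sufficient.

\begin{thm}\label{thm:cutoff}
There are $c,C>0$ with the following property. Let $f(x)=ax^d$ and let the noise in \eqref{eq:chain} be uniform on $K$ consecutive residues, where $\exp(C\sqrt{\log p})\leq K\leq p$. Put $t=\log p/\log K$. Then the chain has a unique stationary distribution $\pi$, which satisfies $\|\pi-U\|_{\TV}\leq\eta(K)^c$. Moreover
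\begin{align}
\min_x\|\mu_x^n-U\|_{\TV}&\geq 1-K^{n-t}&&\text{for all }n,\label{eq:lower}\\
\frac1p\sum_x\|\mu_x^n-U\|_{\TV}&\leq 2\eta(K)^c&&\text{for }n\geq t+C\Bigl(1+\frac{t^3}{\log p}\Bigr),\label{eq:typical}\\
\max_x\|\mu_x^n-U\|_{\TV}&\leq 2\eta(K)^c&&\text{for }n\geq Ct^2.\label{eq:worst}
\end{align}
In particular, if $K=p^{o(1)}$ and $\log K/\sqrt{\log p}\to\infty$, then the chain has cutoff at time $t$ from all but $o(p)$ starting points.
\end{thm}

\begin{remark}
There is no congruence condition on $p$, so $f$ need not be a bijection. The position of the noise interval is arbitrary. After a translation the theorem therefore applies to all maps $a(x+b)^d+b'$, and so to every quadratic polynomial. For $\log K\geq(\log p)^{2/3}$ the transition takes a bounded number of steps.
\end{remark}

Here is an elementary consequence.

\begin{cor}\label{cor:keys}
For each $\delta>0$ there is $C'=C'(d,\delta)$ such that the following holds for every large prime $p$. Starting from any residue, one can reach at least $(1-\delta)p$ residues using at most $\exp(C'\sqrt{\log p})$ operations $x\mapsto x+1$ and $x\mapsto x^d$.
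\end{cor}

For bounded noise we obtain the following improvement of He's bound.

\begin{thm}\label{thm:bounded}
Let $p$ be a sufficiently large prime with $\gcd(d,\frac{p-1}2)=1$, let $f(x)=ax^d$, and let the noise be uniform on $\{-1,1\}$ or on $\{-1,0,1\}$. Let $\pi$ be the law of $X_1$ when $X_0$ is uniform, so that $\pi=U$ for odd $d$. Then
\[ \max_x\|\mu_x^n-\pi\|_{\TV}\leq p^{-1}\qquad\text{for all } n\geq\exp(C\sqrt{\log p}). \]
\end{thm}

This includes the cube map for $p\equiv2\bmod3$ and the square-and-add chain for $p\equiv3\bmod4$, with no added laziness.

\subsection{Unions of short intervals}
A set which traps one of these chains must be close to a union of long intervals that $f$ maps to another such union. Following Browning--Haynes \cite{BH}, He \cite[Section 3]{He} excluded such sets with Weil's bound when the intervals have length at least $p^{1/2+\delta}$. We can take much shorter intervals, and we can also restrict to a multiplicative coset.

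\begin{thm}\label{thm:intervals}
Let $1\leq K\leq p$ and let $A,B\subset\F_p$ be unions of intervals, each having at least $K$ elements. Let $a\in\F_p^\times$ and let $bG$ be a coset of a subgroup $G\leq\F_p^\times$. Then
\[ \#\{x\in A\cap bG: ax^d\in B\}=\frac{|G|}{p-1}\cdot\frac{|A||B|}{p}+O\bigl(\eta(K)^c\sqrt{|A||B|}\bigr). \]
\end{thm}

The dual statement concerns the sums
\[ S_\chi(h,k):=\sum_{x\in\F_p}\chi(x)\,e\Bigl(\frac{hx+akx^d}{p}\Bigr),\qquad e(\theta):=e^{2\pi i\theta}, \]
where $\chi$ is a multiplicative character. We put $\chi(0)=1$ if $\chi$ is trivial and $\chi(0)=0$ otherwise.

\begin{thm}\label{thm:bilinear}
Let $1\leq K\leq p$ and let $I,J\subset\F_p$ be arbitrary intervals with at most $p/K$ elements. For all complex coefficients $\alpha_h,\beta_k$ we have
\[ \sum_{\substack{h\in I,\ k\in J\\ (h,k)\neq(0,0)}}\alpha_h\beta_kS_\chi(h,k)\ll p\,\eta(K)^c\Bigl(\sum_h|\alpha_h|^2\Bigr)^{1/2}\Bigl(\sum_k|\beta_k|^2\Bigr)^{1/2}. \]
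\end{thm}

\begin{remark}
Orthogonality gives this bound without the factor $\eta(K)^c$, and Weil's bound improves on orthogonality only when $|I||J|<p$. Theorem \ref{thm:bilinear} saves a power of $p$ whenever $|I|,|J|\leq p^{1-\delta}$. For the map $1/x$ and for Kloosterman sums, results of this type were derived from expansion in $\mathrm{SL}_2$ by Moshchevitin--Murphy--Shkredov \cite{MMS} and Shkredov \cite{ShkHyp}; see Kim--Lee \cite{KL} for general moduli. The cohomological estimates for bilinear forms in \cite{KMS,FKMS} are designed for a different range, namely lengths near or below $p^{1/2}$.
\end{remark}

\subsection{The idea of the proof}
We bound the norm of an operator by combining an upper bound for the trace of a high power with a lower bound for the number of its large singular values. This strategy is due to Sarnak--Xue \cite{SX} and Bourgain--Gamburd \cite{BG}. In their setting both inputs come from a finite linear group, and we need a substitute for each.

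The trace counts closed chains in which one alternately shifts $x$ and $ax^d$ by small amounts. Once $m$ shifts of each kind are fixed, B\'ezout's theorem allows at most $d^m$ chains, unless the chains move in an algebraic family. We show that such a family forces $m$ coincidences involving the critical point $0$ of the power map. This is so unlikely that the trace is $O(d^m)$ for some $m\asymp\log p/\log K$.

The multiplicity comes from the identity $f(rx)=r^df(x)$. If $\alpha(x)$ correlates with $\beta(f(x))$, then $\alpha(rx)$ correlates equally well with $\beta(r^df(x))$. For primes $r$ up to a small power of $K$, these dilates still vary slowly and are almost orthogonal. Replicating one large sum by small dilations is in the spirit of Burgess \cite{Bur}. Here a correlation of size $\Delta$ leads to an inequality of the shape $K^c(\Delta/4)^{2m}\leq d^m$. This is non-trivial once $\log K$ exceeds a large multiple of $m$, which is the source of the threshold $\exp(C\sqrt{\log p})$.

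For Theorem \ref{thm:cutoff} we first show that at the entropic time a typical $\mu_x^n$ is already fairly flat. As in \cite{BV}, this reduces to counting roots of polynomials. The operator bound then removes the remaining bias in a few more steps; compare the two-stage argument in \cite{EV}.

\subsection{Final remarks}
For bounded noise we do not determine the order of the mixing time. The comparison with random bijections \cite{CD} suggests the following.

\begin{conj}
In the setting of Theorem \ref{thm:bounded}, the mixing time is $O(\log p)$.
\end{conj}

To approach this by our method, one would have to improve on B\'ezout's bound on average over the shifts. We also prove cutoff only from almost all starting points; from every starting point we have the weaker estimate \eqref{eq:worst}.

\begin{conj}
The cutoff in Theorem \ref{thm:cutoff} holds from every starting point.
\end{conj}

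\section{Background}
\subsection{Fourier analysis}
We equip the space of functions $\F_p\to\C$ with the inner product $\langle\alpha,\beta\rangle=\sum_x\alpha(x)\overline{\beta(x)}$, and write $\|\cdot\|$ for the associated norm and operator norm. The \emph{spectrum} of $\alpha$ is the set of $h\in\F_p$ for which $e(hx/p)$ occurs in its Fourier expansion. Let $\Pi$ be the orthogonal projection onto the constants.

A \emph{window of scale $K$} with centre $h_0\in\F_p$ is the set
\[ \{h_0+h: h\in\Z,\ |h|\leq p/K\}\subset\F_p. \]
Let $E_K$ be the orthogonal projection onto the functions whose spectrum lies in the window of scale $K$ centred at $0$.

Write $\|\theta\|_{\R/\Z}$ for the distance from $\theta$ to the nearest integer. For an integer $L\geq1$, summing the geometric series gives
\begin{equation}\label{eq:geom}
\Bigl|\frac1L\sum_{j=1}^Le(j\theta)\Bigr|\leq\frac1{2L\|\theta\|_{\R/\Z}},\qquad\text{and}\qquad \Bigl|\frac1L\sum_{j=1}^Le(j\theta)\Bigr|\geq\frac12\quad\text{if }\|\theta\|_{\R/\Z}\leq\frac1{2L}.
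\end{equation}
We will also use that for $1\leq K\leq p$,
\begin{equation}\label{eq:eta}
K^{-1}\leq\eta(K),\qquad \eta(K^{1/2})=\eta(K)^{1/4}.
\end{equation}

\subsection{The transition operator}
For a multiplicative character $\chi$ put
\[ (F_\chi\beta)(x):=\chi(x)\beta(ax^d). \]
When $\chi$ is trivial we write $F=F_\chi$ and $\delta_\chi=1$; otherwise $\delta_\chi=0$. The power map is at most $d$-to-one, so $\|F_\chi\|\leq\sqrt d$.

The noise defines an operator $(P\beta)(x):=\E\,\beta(x+\eps_1)$, which multiplies $e(hx/p)$ by $\rho(h):=\E\,e(h\eps_1/p)$. The transition operator of the chain is $Q=FP$, and $\mu_x^{n+1}=Q^*\mu_x^n$. For a probability distribution $\nu$ put $D(\nu):=\sqrt p\,\|\nu-U\|$. Then
\begin{equation}\label{eq:D}
D(\nu)^2=p\|\nu\|^2-1\leq p,\qquad \|\nu-U\|_{\TV}\leq\tfrac12D(\nu).
\end{equation}

\subsection{B\'ezout's inequality}
We use the following affine form \cite[Theorem 1]{Hei}. If $m$ polynomials of degree at most $d$ have only finitely many common zeros in $\Fb^{\,m}$, then they have at most $d^m$ common zeros there.

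\section{Closed chains}
In this section $p>d$ and $m\geq3$. For $u,v\in\F_p^m$ let $V(u,v)\subset\Fb^{\,m}$ be the set of solutions of
\begin{equation}\label{eq:system}
x_{i+1}^d=(x_i+u_i)^d+v_i\qquad(1\leq i\leq m),
\end{equation}
where $x_{m+1}:=x_1$. We first show that this set can be infinite only if it contains many special points.

\begin{lemma}\label{lem:critical}
Suppose that $V(u,v)$ is infinite. Then for every $1\leq i\leq m$ there are an index $1\leq l\leq m$ and a point of $V(u,v)$ at which $x_i+u_i=0$ and $x_l=0$.
\end{lemma}

\begin{proof}
The set $V(u,v)$ contains an irreducible curve. Regard the $x_i$ and $y_i:=x_i+u_i$ as elements of its function field $\mathcal K=\Fb(x_1,\ldots,x_m)$. By \eqref{eq:system}, if one $x_i$ were constant then all would be. Hence all $x_i$ and $y_i$ are non-constant.

The space of differentials of $\mathcal K$ over $\Fb$ is non-zero and is spanned by the $\mathrm dx_i$, so at least one $\mathrm dx_i$ is non-zero. Since $p\nmid d$, differentiating \eqref{eq:system} gives
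\[ \mathrm dx_{i+1}=(y_i/x_{i+1})^{d-1}\,\mathrm dx_i. \]
Going once around the cycle, we obtain
\begin{equation}\label{eq:product}
(x_1\cdots x_m)^{d-1}=(y_1\cdots y_m)^{d-1}.
\end{equation}

Now fix $i$ and choose a place of $\mathcal K$ at which the non-constant function $y_i$ vanishes. Then $x_i$ is regular at this place, and by \eqref{eq:system} so are $x_{i+1},x_{i+2},\ldots$ in turn. Their values form a point of $V(u,v)$ with $x_i+u_i=0$. The right-hand side of \eqref{eq:product} vanishes there because $d\geq2$. Hence some $x_l$ vanishes too.
\end{proof}

\begin{prop}\label{prop:count}
Let $u_1,v_1,\ldots,u_m,v_m$ be independent random elements of $\F_p$, each taking any given value with probability at most $1/L$. If $L\geq(2d)^{2m}$ and $L^m\geq p^4$, then
\[ \E\,\#\bigl(V(u,v)\cap\F_p^m\bigr)\leq2d^m. \]
\end{prop}

\begin{proof}
Call $(x_j,\ldots,x_k)$, where $1\leq j\leq k\leq m$, a \emph{partial solution} if its entries lie in $\Fb$ and satisfy the equations \eqref{eq:system} with indices $j,\ldots,k-1$. If either end is prescribed, there are at most $d^{k-j}$ partial solutions.

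Let $\mathcal X_i$ be the set of values of $-x_i$ over all partial solutions $(x_l,\ldots,x_i)$ with $l\leq i$ and $x_l=0$. It depends only on the pairs $(u_k,v_k)$ with $k<i$. Let $\mathcal Y_i$ be the set of values of $x_{i+1}^d$ over all partial solutions $(x_{i+1},\ldots,x_l)$ with $i<l\leq m$ and $x_l=0$. It depends only on the pairs with $k>i$. Each of these sets has at most $1+d+\cdots+d^{m-1}\leq d^m$ elements.

Suppose that $V(u,v)$ is infinite, and apply Lemma \ref{lem:critical} to an index $i$. If $l\leq i$, then $u_i\in\mathcal X_i$. If $l>i$, then the $i$th equation reads $x_{i+1}^d=v_i$, and so $v_i\in\mathcal Y_i$. One of these two alternatives holds for at least $m/2$ indices.

Fix a set $S$ of indices. Revealing the pairs $(u_k,v_k)$ in increasing order of $k$ gives
\[ \Pr(u_i\in\mathcal X_i\text{ for all }i\in S)\leq(d^m/L)^{|S|}. \]
Revealing them in decreasing order gives the same bound for the events $v_i\in\mathcal Y_i$. By hypothesis $d^m/L\leq2^{-m}L^{-1/2}$. Since $m\geq 3$, it follows that
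\[ \Pr(V(u,v)\text{ is infinite})\leq2^{m+1}\bigl(2^{-m}L^{-1/2}\bigr)^{m/2}\leq L^{-m/4}\leq p^{-1}. \]

In every case $V(u,v)$ has at most $pd^{m-1}$ points in $\F_p^m$, as one sees by choosing $x_1,x_2,\ldots$ successively. When it is finite, it has at most $d^m$ points by B\'ezout's inequality. The expectation is therefore at most $d^m+d^{m-1}$.
\end{proof}

\section{From closed chains to bilinear forms}
The aim of this section is the following estimate.

\begin{prop}\label{prop:main}
Let $1\leq K\leq p$. Suppose that the spectrum of $\alpha$ lies in a window $I$ and the spectrum of $\beta$ in a window $J$, both of scale $K$. Then for every $a\in\F_p^\times$ and every $\chi$,
\[ \langle\alpha,F_\chi\beta\rangle=\delta_\chi\langle\Pi\alpha,\Pi\beta\rangle+O\bigl(\eta(K)^c\|\alpha\|\|\beta\|\bigr). \]
One may take $c=1/(1212d^2)$.
\end{prop}

\subsection{The trace}
For $\theta\in\R$ and an integer $1\leq L\leq p$ define
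\[ (P_\theta\alpha)(x):=\frac1L\sum_{j=1}^Le(-j\theta)\alpha(x+j). \]
This operator multiplies $e(hx/p)$ by $L^{-1}\sum_{j=1}^Le(j(h/p-\theta))$.

\begin{lemma}\label{lem:trace}
Let $p>d$, $m\geq3$, $L\geq(2d)^{2m}$ and $L^m\geq p^4$. For all $\theta,\theta'\in\R$, the operator $T=P_\theta^*F_\chi P_{\theta'}$ satisfies
\[ \tr\bigl((TT^*)^m\bigr)=\tr\bigl((T^*T)^m\bigr)\leq2d^m. \]
\end{lemma}

\begin{proof}
Let $s$ be the law on $\F_p$ of the difference of two independent uniform elements of $\{1,\ldots,L\}$. Then $s\leq1/L$. The $(x,y)$ entries of $M=P_\theta P_\theta^*$ and $M'=P_{\theta'}P_{\theta'}^*$ have modulus at most $s(y-x)$. Hence the $(y,x)$ entry of $F_\chi M'F_\chi^*$ has modulus at most $s(ax^d-ay^d)$. By cyclicity of the trace,
\[ \tr\bigl((TT^*)^m\bigr)=\tr\bigl((MF_\chi M'F_\chi^*)^m\bigr)\leq\sum_{x,y\in\F_p^m}\ \prod_{i=1}^ms(y_i-x_i)\,s(ax_{i+1}^d-ay_i^d). \]
The right-hand side equals $\E\,\#(V(u,v)\cap\F_p^m)$, where the variables $u_i$ and $av_i$ are independent with law $s$. Now apply Proposition \ref{prop:count}.
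\end{proof}

\subsection{Dilates of a window}
The next lemma will supply the almost orthogonality of the dilates.

\begin{lemma}\label{lem:overlap}
Let $I$ be a window of scale $K\leq p$. Let $q\geq1$ be an integer and suppose that $6R^{2q}<K$. Then every $k\in\F_p^\times$ lies in $r^qI$ for at most $\log_2p$ primes $r\leq R$.
\end{lemma}

\begin{proof}
Let $h_0$ be the centre of $I$. We may assume that $k=r_1^q(h_0+h_1)=r_2^q(h_0+h_2)$ for two distinct primes $r_1,r_2\leq R$ and integers $|h_1|,|h_2|\leq p/K$. Put $w=r_1^q-r_2^q$. Then $0<|w|<R^q<p$ and
\[ wh_0\equiv r_2^qh_2-r_1^qh_1\pmod p. \]
It follows that every element of $wI$ is represented by an integ of absolute value at most $3R^qp/K$.

If $k\in r^qI$ with $r\leq R$, then $wk\equiv r^qz$ for such an integer $z$, and $|r^qz|\leq3R^{2q}p/K<p/2$. Thus $r$ divides the representative of $wk$ in $(-p/2,p/2)$. This representative is non-zero and does not depend on $r$, and it has at most $\log_2p$ prime factors.
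\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
Since $\|F_\chi\|\leq\sqrt d$, we may assume that $\log K\geq C_1\sqrt{\log p}$, with $C_1$ as large as we please in terms of $d$. In particular $p$ is large.

We have $\langle\Pi\alpha,F_\chi\Pi\beta\rangle=\delta_\chi\langle\Pi\alpha,\Pi\beta\rangle$. After splitting off the means of $\alpha$ and $\beta$, it therefore suffices to bound
\[ \Delta:=|\langle\alpha,F_\chi\beta\rangle| \]
when $\|\alpha\|=\|\beta\|=1$ and at least one of the two functions has mean zero. Put
\[ R=K^{1/(3d)},\qquad L=\lfloor R^{1/8}\rfloor,\qquad m=\Bigl\lceil\frac{4\log p}{\log L}\Bigr\rceil. \]
Then
\begin{equation}\label{eq:params}
\log L\geq\frac{\log K}{25d},\qquad 4\leq m\leq\frac{101\,d\log p}{\log K}.
\end{equation}
For large $C_1$ the hypotheses of Lemma \ref{lem:trace} hold, and we also have $6R^{2d}<K$ and $R^d/K\leq1/(4L)$.

Let $h_0,k_0$ be the centres of $I,J$. Divide $\R/\Z$ into $2L$ equal arcs. By the pigeonhole principle and Chebyshev's estimate, there are $\theta,\theta'\in\R$ and a set $\mathcal R$ of $\gg R/(L^2\log R)$ primes $r\leq R$ such that
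\[ \Bigl\|\frac{rh_0}p-\theta\Bigr\|_{\R/\Z}\leq\frac1{4L},\qquad \Bigl\|\frac{r^dk_0}p-\theta'\Bigr\|_{\R/\Z}\leq\frac1{4L}\qquad(r\in\mathcal R). \]
As $R\geq\exp(\sqrt{\log p})$ and $p$ is large, we have
\begin{equation}\label{eq:many}
|\mathcal R|\geq2R^{1/2}\log_2p.
\end{equation}

For $r\in\mathcal R$ define the unit vectors $\alpha_r(x)=\alpha(rx)$ and $\beta_r(x)=\beta(r^dx)$. Substituting $x\mapsto x/r$ gives
\[ |\langle\alpha_r,F_\chi\beta_r\rangle|=\Delta. \]
The spectra of $\alpha_r$ and $\beta_r$ lie in $rI$ and $r^dJ$ respectively. By our choices, $h/p$ is within $1/(2L)$ of $\theta$ modulo $1$ for all $h\in rI$, and $k/p$ is within $1/(2L)$ of $\theta'$ for all $k\in r^dJ$. By \eqref{eq:geom} we can therefore write
\[ \alpha_r=P_\theta\alpha_r',\qquad\beta_r=P_{\theta'}\beta_r', \]
where $\alpha_r',\beta_r'$ have the same spectra as $\alpha_r,\beta_r$ and have norm at most $2$. With $T$ as in Lemma \ref{lem:trace}, this gives $|\langle\alpha_r',T\beta_r'\rangle|=\Delta$.

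Suppose first that $\alpha$ has mean zero. Put $\phi_r=\alpha_r'/\|\alpha_r'\|$, so that $\|T^*\phi_r\|\geq\Delta/4$. The spectral theorem and Jensen's inequality give
\begin{equation}\label{eq:jensen}
\langle(TT^*)^m\phi_r,\phi_r\rangle\geq\|T^*\phi_r\|^{2m}\geq(\Delta/4)^{2m}.
\end{equation}
The spectrum of $\phi_r$ lies in $rI\setminus\{0\}$. For any function $\psi$, the quantity $|\langle\psi,\phi_r\rangle|$ is at most the norm of the part of $\psi$ with frequencies in this set. By Lemma \ref{lem:overlap} with $q=1$, we get
\[ \sum_{r\in\mathcal R}|\langle\psi,\phi_r\rangle|^2\leq(\log_2p)\|\psi\|^2. \]
Apply this to each vector of an orthonormal eigenbasis of the positive semidefinite operator $(TT^*)^m$. Together with \eqref{eq:jensen} and Lemma \ref{lem:trace}, it yields
\begin{equation}\label{eq:key}
|\mathcal R|(\Delta/4)^{2m}\leq(\log_2p)\tr\bigl((TT^*)^m\bigr)\leq2d^m\log_2p.
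\end{equation}
If instead $\beta$ has mean zero, the same argument with $\phi_r=\beta_r'/\|\beta_r'\|$, the operator $T^*T$ and $q=d$ again gives \eqref{eq:key}.

Finally, \eqref{eq:key}, \eqref{eq:many} and \eqref{eq:params} imply
\[ \Delta\leq4\sqrt d\,R^{-1/(4m)}\leq4\sqrt d\,\eta(K)^{1/(1212d^2)}, \]
which completes the proof.\qed

\begin{proof}[Proof of Theorem \ref{thm:bilinear}]
Put $\alpha(x)=\sum_{h\in I}\overline{\alpha_h}\,e(-hx/p)$ and $\beta(x)=\sum_{k\in J}\beta_ke(kx/p)$. The sum to be estimated is $\langle F_\chi\beta,\alpha\rangle-\delta_\chi\langle\Pi\beta,\Pi\alpha\rangle$. The claim follows from Proposition \ref{prop:main} and Parseval's identity.
\end{proof}

\section{The chain at the entropic time}
In this section the noise is uniform on a set $\mathcal N$ of $K$ consecutive residues, where $2\leq K\leq p$ and $p>d$. We record the two estimates behind Theorem \ref{thm:cutoff}.

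\begin{lemma}\label{lem:collision}
If $K^n\geq p$, then $p^{-1}\sum_xD(\mu_x^n)^2\leq d^n$.
\end{lemma}

\begin{proof}
For $\mathbf j\in\mathcal N^n$ define polynomials by $g_0=X$ and $g_i=ag_{i-1}^d+j_i$. Then $\mu_x^n$ is the law of $g_n(x)$ for uniform $\mathbf j$. The polynomial $g_i$ has degree $d^i$, and its leading coefficient does not depend on $\mathbf j$.

We claim that $g_n$ determines $\mathbf j$. Suppose that $\mathbf j'$ gives polynomials $\tilde g_i$ with $\tilde g_n=g_n$. Then
\[ a\,(g_{n-1}-\tilde g_{n-1})\sum_{k=0}^{d-1}g_{n-1}^{\,k}\,\tilde g_{n-1}^{\,d-1-k}=j_n'-j_n. \]
All $d$ terms of the sum have the same leading monomial, so the sum has positive degree. Hence $g_{n-1}=\tilde g_{n-1}$ and $j_n=j_n'$, and the claim follows by induction.

For $\mathbf j\neq\mathbf j'$ the equation $g_n(x)=\tilde g_n(x)$ therefore has at most $d^n$ solutions. Consequently
\[ \sum_x\|\mu_x^n\|^2=K^{-2n}\sum_{\mathbf j,\mathbf j'}\#\{x\in\F_p:g_n(x)=\tilde g_n(x)\}\leq pK^{-n}+d^n\leq1+d^n, \]
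and we conclude by \eqref{eq:D}.
\end{proof}

\begin{lemma}\label{lem:twostep}
We have $\|Q^2-\Pi\|\ll\eta(K)^c$.
\end{lemma}

\begin{proof}
Put $E=E_{\sqrt K}$. By \eqref{eq:geom} we have $\|P-PE\|\leq K^{-1/2}$. Since $P$ is a contraction commuting with $E$, this gives
\[ \|PFP-P(EFE)P\|\ll K^{-1/2}. \]
Proposition \ref{prop:main} shows that $\|EFE-\Pi\|\ll\eta(\sqrt K)^c$. Now use $P\Pi P=\Pi$, $F\Pi=\Pi$, $Q^2=F(PFP)$ and \eqref{eq:eta}.
\end{proof}

\section{Proof of equidistribution}
\subsection{Cutoff}
\begin{proof}[Proof of Theorem \ref{thm:cutoff}]
The support of $\mu_x^n$ has at most $K^n=pK^{n-t}$ elements, which gives \eqref{eq:lower}.

By Lemma \ref{lem:twostep} we can choose $c$, and then the constant $C$ in the hypothesis on $K$, so that
\[ \|Q^2-\Pi\|\leq\tau:=\eta(K)^c=\exp\Bigl(-\frac{c\log p}{t^2}\Bigr)\leq\frac12. \]
Then $(Q^*)^2$ strictly contracts the functions of mean zero, so the stationary distribution is unique.

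For any probability distribution $\nu$ we have $(Q^*)^2\nu-U=(Q^2-\Pi)^*\nu$. Therefore $D((Q^*)^2\nu)\leq\tau(1+D(\nu))$, and iterating gives
\begin{equation}\label{eq:iterate}
D\bigl((Q^*)^{2k}\nu\bigr)\leq\tau^kD(\nu)+2\tau\qquad(k\geq0).
\end{equation}
Taking $\nu=\pi$ and letting $k\to\infty$ gives $\|\pi-U\|_{\TV}\leq\tau$.

For \eqref{eq:worst}, write $n=n_0+2k$ with $n_0\in\{0,1\}$ and take $\nu=\mu_x^{n_0}$. If $C$ is large then $k\geq1+t^2/c$, so $\tau^kD(\nu)\leq\tau^k\sqrt p\leq\tau$. The bound follows from \eqref{eq:iterate} and \eqref{eq:D}.

For \eqref{eq:typical}, write $n=n_0+2k$ with $t\leq n_0\leq t+2$. By \eqref{eq:iterate}, Lemma \ref{lem:collision} and the Cauchy--Schwarz inequality,
\[ \frac1p\sum_xD(\mu_x^n)\leq\tau^kd^{n_0/2}+2\tau\leq\tau^kd^{3t/2}+2\tau. \]
The right-hand side is at most $3\tau$ as soon as
\[ k\geq1+\frac{3\log d}{2c}\cdot\frac{t^3}{\log p}, \]
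and this holds in the stated range if $C$ is large.

Under the hypotheses of the last assertion we have $t\to\infty$ and $t^2=o(\log p)$. Hence $\tau\to0$ and $1+t^3/\log p=o(t)$. Apply Markov's inequality to \eqref{eq:typical} at the least admissible $n$, and recall that the distance to $\pi$ does not increase with $n$. Together with \eqref{eq:lower}, this proves cutoff from all but $o(p)$ starting points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:keys}]
Take $a=1$ and noise uniform on $\{1,\ldots,K\}$, where $K=\lceil\exp(A\sqrt{\log p})\rceil$. Choose $A$ so large that Theorem \ref{thm:cutoff} applies and $2\eta(K)^c\leq\delta$. By \eqref{eq:worst}, the support of $\mu_x^n$ has at least $(1-\delta)p$ elements for some $n\ll\log p$. Each of them is reached from $x$ with at most $n(K+1)$ operations.
\end{proof}

\subsection{Bounded noise}
\begin{proof}[Proof of Theorem \ref{thm:bounded}]
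If the noise is uniform on $\{-1,1\}$, replace $X_n$ by $X_n/2$. This changes $a$ to $2^{d-1}a$ and divides the noise by $2$ in $\F_p$. In both cases we may thus assume that the noise is symmetric and has two atoms of mass at least $1/3$ which differ by $1$. Then
\[ 1-|\rho(h)|^2\geq\tfrac29\bigl(1-\cos(2\pi h/p)\bigr)\geq\|h/p\|_{\R/\Z}^2. \]
Hence, for every function $\psi$ and every $K\geq1$,
\begin{equation}\label{eq:dirichlet}
\|(1-E_K)\psi\|^2\leq K^2\bigl(\|\psi\|^2-\|P\psi\|^2\bigr).
\end{equation}
By Proposition \ref{prop:main} we can fix $K=\exp(C_2\sqrt{\log p})\leq p$, with $C_2$ depending only on $d$, so that $E=E_K$ satisfies $\|EFE-\Pi\|\leq1/2$.

Let $\mathcal H$ be the space of all functions if $d$ is odd, and the space of even functions if $d$ is even. Since $\gcd(d,\frac{p-1}2)=1$, the map $f$ permutes $\F_p$ in the first case. In the second case it fixes $0$ and permutes $\F_p^\times/\{\pm1\}$. Thus $F$ is unitary on $\mathcal H$ and preserves means there. The operators $P$ and $E$ preserve $\mathcal H$, and $Q$ maps every function into $\mathcal H$.

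Let $\phi\in\mathcal H$ be a unit vector of mean zero. Put $\beta=P\phi$ and $\alpha=F\beta$, and define $\delta\in[0,1]$ by $\|P\alpha\|^2=1-\delta$. Since
\[ 1=\|\phi\|^2\geq\|P\phi\|^2=\|\alpha\|^2\geq\|P\alpha\|^2=1-\delta, \]
the inequality \eqref{eq:dirichlet} gives
\[ \|(1-E)\beta\|\leq\|(1-E)\phi\|\leq K\sqrt\delta,\qquad\|(1-E)\alpha\|\leq K\sqrt\delta. \]
It follows that
\[ 1-\delta\leq\langle\alpha,F\beta\rangle\leq|\langle E\alpha,FE\beta\rangle|+2K\sqrt\delta\leq\tfrac12+2K\sqrt\delta. \]
Hence $\delta\geq(6K)^{-2}$, and so $\|Q^2\phi\|=\|P\alpha\|\leq\exp(-1/(72K^2))$.

Finally let $A\subset\F_p$. The function $\psi=Q1_A-\pi(A)$ lies in $\mathcal H$, has mean zero, and has norm at most $\sqrt p$. Therefore
\[ |\mu_x^n(A)-\pi(A)|=|(Q^{n-1}\psi)(x)|\leq\sqrt p\,\exp\Bigl(-\frac{\lfloor(n-1)/2\rfloor}{72K^2}\Bigr). \]
This is at most $1/p$ for $n\geq300K^2\log p$, which proves the theorem.
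\end{proof}

\subsection{Unions of intervals}
\begin{proof}[Proof of Theorem \ref{thm:intervals}]
Let $E=E_{\sqrt K}$ and $L=\lceil\sqrt K\rceil$, and let $P_0$ be the average over the shifts $1,\ldots,L$. By \eqref{eq:geom}, the multiplier of $P_0$ has modulus at most $1/2$ on the frequencies removed by $E$.

The set $A$ consists of at most $|A|/K$ maximal intervals. Its symmetric difference with $A-j$ therefore has at most $2j|A|/K$ elements, and so
\[ \|(1-E)1_A\|\leq2\|(1-P_0)1_A\|\ll K^{-1/4}|A|^{1/2}. \]
The same holds for $B$. Apply Proposition \ref{prop:main} to $E1_A$ and $E1_B$ and use \eqref{eq:eta}. For every $\chi$ we obtain
\[ \langle F_\chi1_B,1_A\rangle=\delta_\chi\frac{|A||B|}p+O\bigl(\eta(K)^c\sqrt{|A||B|}\bigr). \]
Now multiply by $\overline{\chi(b)}$ and average over the $(p-1)/|G|$ characters that are trivial on $G$. The left-hand side becomes the required count, apart from a contribution of at most $1$ from $x=0$. This contribution occurs only if $A$ and $B$ are non-empty, and then $1\leq K^{-1}\sqrt{|A||B|}$, so it is absorbed by the error term.
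\end{proof}

\end{document}
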